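# Exactness of the Yamabe magnetization profile in the four-dimensional $\phi^4$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the critical lattice $\phi^4$ model in four dimensions, in a bounded domain of size $R$ with fixed boundary spins. At the saddle-point level its magnetization profile is known to solve the Yamabe problem in the domain. We prove that this profile is asymptotically exact for the fluctuating model. The result holds for every sufficiently small fixed coupling, every positive value of the boundary spins and every bounded Lipschitz domain. Fluctuations only change the normalization: the magnetization is of order $(\ln R)^{1/2}/R$, with an explicit amplitude that is universal once the field is normalized by its bulk two-point function. In a slab, the limit is the lemniscatic Weierstrass profile.

## I. INTRODUCTION

At a critical point, a boundary that orders the spins is felt throughout the sample. The resulting magnetization profile is a basic object of boundary critical phenomena [1] and enters the computation of critical Casimir forces [2]. Gori and Trombettoni [3] proposed that this profile is governed by a metric of constant curvature on the domain. Galvani, Gori and Trombettoni [4] showed that, at the upper critical dimension, the saddle-point equation is the Yamabe equation for this metric. They compared its solution with simulations of the four-dimensional Ising model, and pointed out that no proof of its exactness was available.

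Much is known rigorously about the bulk of the weakly coupled $\phi^4$ model in $d=4$. This includes its two-point function, its logarithmic corrections and its scaling on a torus [5–9]. Less is known with fixed boundary spins. After work of Handa, Heydenreich and Sakai in $d>4$ [10], van Engelenburg, Garban, Panis and Severo [11] proved that the critical Ising magnetization at the center of a four-dimensional box lies between $c/R$ and $C(\ln R)^{5/2}/R$. They conjectured that it equals $(\ln R)^{\hat\rho+o(1)}/R$ for some $\hat\rho\in(0,5/2)$. To our knowledge, neither this exponent nor the limiting profile had been established for a four-dimensional model in this universality class.

This paper has three aims, all for the weakly coupled $\phi^4$ model. The first is to prove that the Yamabe profile is the true scaling limit in a general domain. The second is to prove that $\hat\rho=1/2$ and to determine the amplitude. Both take the values that one would guess by inserting the running coupling into the saddle-point equation. The third is to specialize the result to the slab.

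The difficulty is that the field near the boundary is far too large for the existing renormalization group estimates. We therefore use those estimates only on a torus in a weak magnetic field, and we reach the bounded domain through correlation inequalities.

Several ingredients come from earlier work. The renormalization group flow is that of Bauerschmidt, Brydges and Slade [7]. Interpolating between temperature and field goes back to Aizenman and Fernández [12], and was recently used by Panis [13]. A recursion over scales, fed by bounds on the magnetization in a field, appears in [11]. Our use of the Ding–Song–Sun inequality [14] follows Bauerschmidt and Dagallier [15].

The paper is organized as follows. Section II states the result. Section III derives the saddle-point equation on a torus, with error bounds, and Sec. IV replaces the boundary by a magnetic field. Section V completes the proof, and Sec. VI treats the slab. The appendices state the published results that we use.

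## II. MAGNETIZATION PROFILES

### A. Boundary conditions

For a finite set $A\subset\mathbb Z^4$ we consider real spins with weight $e^{-H}$, where

$$H=\frac12\sum_{\{x,y\}\cap A\neq\emptyset}(\phi_x-\phi_y)^2+\sum_{x\in A}\Big(\frac g4\phi_x^4+\frac\nu2\phi_x^2\Big).\tag{1}$$

The first sum runs over nearest-neighbor bonds, and $\phi=b$ outside $A$. The case $b>0$ gives fixed boundary conditions, and $b=0$ gives free ones.

Unless stated otherwise, $\nu$ is the bulk critical value $\nu_c(g)$. We write $m_A^b(x)=\langle\phi_x\rangle$, and $m_A^b(x;h)$ when $-\sum_x h_x\phi_x$ is added to $H$. For small $g$, the bulk critical two-point function obeys [8]

$$G(x)\sim\frac{Z}{4\pi^2|x|^2},\qquad Z=1+O(g).\tag{2}$$

### B. The Yamabe equation

Let $\Omega\subset\mathbb R^4$ be a bounded Lipschitz domain. The Yamabe metric is $\delta_{ij}/\gamma_\Omega^2$, where $u_\Omega=1/\gamma_\Omega>0$ solves

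$$\Delta u=2u^3\ \text{ in }\Omega,\qquad u\to\infty\ \text{ at }\partial\Omega.\tag{3}$$

The solution exists and is unique [16,17], and it decreases when the domain grows.

If smooth domains approach $\Omega$ monotonically, from inside or from outside, their solutions converge locally uniformly to $u_\Omega$. Indeed, the monotone limit solves the equation, so only its blow-up has to be checked. From inside, the limit dominates $u_\Omega$. From outside, a point at distance $d$ from $\partial\Omega$ lies within $Cd$ of an exterior ball of radius $r\asymp d$. Comparison with the solution $2r/(|x-x_0|^2-r^2)$ outside this ball shows that the limit is at least $c/d$.

### C. Main result

**Theorem.** *There is $g_*>0$ such that the following holds for $0<g<g_*$. Let $b>0$, let $\Omega\subset\mathbb R^4$ be a bounded Lipschitz domain, and let $A_R=R\Omega\cap\mathbb Z^4$. If $x_R/R\to x\in\Omega$, then*

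$$\lim_{R\to\infty}\frac{R}{\sqrt{\ln R}}\;m^b_{A_R}(x_R)=\frac{c_*}{\gamma_\Omega(x)},\qquad c_*=\frac{3\sqrt Z}{2\pi}.\tag{4}$$

By (2), this is equivalent to a statement in which neither $g$ nor $b$ appears:

$$\frac{m^b_{A_R}(x_R)^2}{G(Re_1)}\sim\frac{9\ln R}{\gamma_\Omega(x)^2}.\tag{5}$$

Throughout, $\lambda=\ln R$, and $R$ is large. We first fix a large block factor $L$ for the renormalization group, and then take $g$ small. Constants may depend on $L$, $g$, $b$ and the domains, but not on $R$. The exceptions are those called *absolute*, which depend on none of these.

## III. THE SADDLE-POINT EQUATION ON A TORUS

### A. The coarse field

Let $T$ be the torus of side $L^N$, with $R\lambda^4\le L^N<LR\lambda^4$. On $T$ we take

$$\nu=\nu_c+\varepsilon,\qquad\varepsilon=R^{-2}\lambda^{-4}.$$

By (A7) of Appendix A, the correlation length is at most $CR\lambda^{13/6}$. The Simon–Lieb inequality (A5), applied to a box of radius $L^N/3$, then gives in zero field

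$$\langle\phi_x\phi_y\rangle_T\le c\,(1+|x-y|^2)^{-1},\tag{6}$$

with $c$ absolute.

In this section and in Sec. V A, spins are measured in units of $(1+z_0)^{1/2}$, a factor that tends to $\sqrt Z$ (Appendix B). The weight is then a Gaussian measure of covariance $D^{-1}$ times an interaction $\mathcal Z_0(\phi)$. Here $D=-\Delta+M^2$, with $M^2\le R^{-2}\lambda^{-4}$.

Choose an amplitude $a\in[\lambda^{1/2}/R,\ \lambda^3/R]$, and a scale $\ell=L^j$ such that

$$\lambda^{1/6}\le a\ell<L\lambda^{1/6}.\tag{7}$$

The torus contains at most $C\lambda^{28}$ blocks $B$ of side $\ell$. The running coupling at this scale satisfies

$$g_j\sim\frac{8\pi^2}{9\lambda}.\tag{8}$$

With the fixed integer $p$ of Appendix B, put

$$\|f\|=\max_{|\alpha|\le p}\ell^{|\alpha|}\sup|\nabla^\alpha f|.$$

Let $[f]$ be the same maximum without the term $\alpha=0$. Let $\|f\|_B$ be the same maximum with the supremum restricted to $B$.

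Write $D^{-1}=\Gamma+\Gamma'$, where $\Gamma=C_1+\dots+C_j$ is the sum of the first $j$ finite-range covariances. Define

$$P=\Gamma'D=1-\Gamma D.$$

The kernel of $P$ is even and has range at most $\ell$. It equals $\sum_{i>j}DC_i$, so (B1) gives

$$|\nabla^\alpha P|\le c\,\ell^{-4-|\alpha|},\qquad\sum_xP(x)=1+O(M^2\ell^2),\qquad\sum_x|\Gamma(x)|\le C\ell^2,\tag{9}$$

where $c$ is absolute for $\alpha$ of bounded order.

In a field $h$, with magnetization $m$, define the coarse field and its mean by

$$\psi=P\phi+\Gamma h+\eta,\qquad v=\langle\psi\rangle=Pm+\Gamma h.\tag{10}$$

Here $\eta$ is an independent centered Gaussian field of covariance $P\Gamma\le\Gamma'$.

To find the law of $\psi$, first omit $\mathcal Z_0$. Then $\phi=\psi+\zeta$, with independent $\psi\sim\mathcal N(D^{-1}h,\Gamma')$ and $\zeta\sim\mathcal N(0,\Gamma)$, and (10) is the conditional law of $\psi$ given $\phi$. Reweighting by $\mathcal Z_0(\phi)$ does not change this conditional law. Hence $\psi$ has law proportional to

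$$e^{-U(\psi)}\,\mathcal N(D^{-1}h,\Gamma')(d\psi),\qquad e^{-U(\psi)}=\mathbb E_\zeta\,\mathcal Z_0(\psi+\zeta).\tag{11}$$

**Lemma 1.** *There is an absolute constant $c_1$ such that, with $s=c_1\sqrt{\ln\lambda}$ and for every $h$,*

$$\operatorname{Prob}\big(\|\psi-v\|\ge s/\ell\big)\le\lambda^{-90}.\tag{12}$$

*Proof.* By (A4), (6) and (9), the centered variable $\nabla^\alpha P(\phi-m)(x)$ is sub-Gaussian with variance parameter at most

$$c\,\ell^{-8-2|\alpha|}\sum_{|y|,|z|\le c\ell}(1+|y-z|^2)^{-1}\le c\,\ell^{-2-2|\alpha|}.$$

By (B1), the same bound holds for $\nabla^\alpha\eta(x)$. On a block, every function satisfies

$$\max_B|f|\le\sum_{\beta\in\{0,1\}^4}\ell^{|\beta|}\operatorname{avg}_B|\nabla^\beta f|,$$

by iterating the one-dimensional inequality. Jensen's inequality therefore gives

$$\operatorname{Prob}\big(\ell\|\psi-v\|_B\ge t\big)\le2e^{-t^2/c},$$

with $c$ absolute. A union bound over the blocks proves (12). ∎

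The effective action is controlled on the convex set

$$\mathcal F=\{\psi:\ \|\psi\|\le\lambda^{1/5}/\ell,\ \ [\psi]\le4s/\ell\}.$$

Appendix B deduces from the published renormalization group bounds that, on $\mathcal F$,

$$U(\psi)=\text{const}+\frac{g_j}4\sum_x\psi_x^4+E(\psi).\tag{13}$$

For any $e$ supported within distance $C\ell$ of a site $x$, and any $f$, the remainder obeys

$$|E'(\psi)e|\le C\lambda^{-3/4}\ell\,\|e\|,\tag{14}$$

$$|E''(\psi)(e,f)|\le C\lambda^{-1}\ell^2\|e\|\sum_Be^{-c\operatorname{dist}(x,B)/\ell}\|f\|_B.\tag{15}$$

### B. Equation for the mean

We call a field *admissible* if $h\ge0$ and $\|h\|\le Ca^3/\lambda$, for a constant $C$ fixed in advance.

**Proposition 2.** *If $h$ is admissible, then $0\le m\le Ca$, $\|v\|\le Ca$, $[v]\le C\lambda^{-1/3}a$, and*

$$\big|-\Delta v+g_jv^3-h\big|\le\lambda^{-1/7}\,a^3/\lambda.\tag{16}$$

*Proof.* Assume for the moment that

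$$\sup m\le C'a,\qquad[v]\le1/\ell,\tag{17}$$

for some constant $C'$. Then $\|v\|\le Ca$ by (9) and (10).

Let $\chi(\psi)$ equal $1$ when $\|\psi-v\|\le s/\ell$, equal $0$ when $\|\psi-v\|\ge2s/\ell$, and be linear in $\|\psi-v\|$ in between. Its support lies in $\mathcal F$. Gaussian integration by parts in (11), in the direction $e_x=P\delta_x=\Gamma'D\delta_x$, gives the exact identity

$$Dv-h+\langle\chi\,P\nabla U(\psi)\rangle=r,\tag{18}$$

where $\nabla U$ is the gradient with respect to the spins and

$$r(x)=\langle(1-\chi)(D\psi-h)(x)\rangle+\langle\partial_{e_x}\chi\rangle.$$

Both terms of $r$ are supported on the event in (12). We have $D\psi-h=D(\psi-v)+DPm-Ph$, so the $L^2$ norm of $\nabla^\alpha(D\psi-h)(x)$ is at most $Ca\ell^{-2-|\alpha|}$. Also $|\partial_e\chi|\le\ell\|e\|/s$. The Cauchy–Schwarz inequality yields

$$\|r\|\le\lambda^{-40}\ell^{-3}.\tag{19}$$

On the support of $\chi$, Eqs. (7), (9) and (14) give

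$$g_j\|P(\psi^3-v^3)\|\le Cs\lambda^{-1/6}a^3/\lambda,\qquad\|P\nabla E\|\le C\lambda^{-1/4}a^3/\lambda.$$

Inserting these bounds in (18), we find

$$\|Dv-h+g_jP(v^3)\|\le Cs\lambda^{-1/6}a^3/\lambda.\tag{20}$$

In particular $\|\Delta v\|\le Ca^3/\lambda$.

For every function $f$ and every $r_0\ge1$,

$$\sup|\nabla f|\le C\big(r_0^{-1}\sup|f|+r_0\sup|\Delta f|\big).$$

This holds because the gradient of the kernel of $(-\Delta+r_0^{-2})^{-1}$ has $\ell^1$ norm at most $Cr_0$. Apply it to $f=\nabla^\beta v$, for $|\beta|<p$, with $r_0=\lambda^{1/2}/a$. The result is

$$[v]\le C\lambda^{-1/3}a\le\frac1{2\ell}.\tag{21}$$

Hence $P(v^3)=v^3+O(\lambda^{-1/3}a^3)$, and (16) follows from (20).

It remains to remove assumption (17). For a constant admissible field, $v$ is constant and $v=m+o(a)$. Equation (16) then gives $m\le C''a$, with $C''$ independent of $C'$. Choose $C'=2C''$. By continuity along $th$, $0\le t\le1$, the first bound in (17) never fails.

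By Griffiths' inequality, that bound then holds for every admissible field. A second continuity argument along $th$, now using (21), establishes the second bound in (17). ∎

### C. Linear response

The error in (16) is additive. To prove screening, we need an error proportional to the response itself. Let $q(x)=\ell^{-4}e^{-c|x|/\ell}$, with $c>0$ small.

**Proposition 3.** *Let $h$ and $h'=h+k$ be admissible, with $k\ge0$ and $\|k\|\le C\lambda^{-8}R^{-3}$. Let $w=m'-m\ge0$ be the difference of the magnetizations. Let $Y$ be the set of sites within distance $C\ell$ of the support of $k$. Then, pointwise,*

$$\big|(D+3g_jv^2P)Pw\big|\le\lambda^{-1/7}\frac{a^2}{\lambda}\,q*w+C\|k\|\,q*1_Y+C\lambda^{-40}\ell^{-3}.\tag{22}$$

*Proof.* By (A4) and (6), $w\le CL^{2N}\|k\|\le C/R$. Thus $\|v'-v\|\le C/\ell$.

Use (A2) to couple the two models so that $\phi'\ge\phi$, and take the same noise $\eta$ in both. Then $\psi'-\psi=P(\phi'-\phi)+\Gamma k$. Since $\phi'-\phi$ is nonnegative with mean $w$,

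$$\big\langle\|\psi'-\psi\|_B\big\rangle\le C\ell^{-4}\sum_{\operatorname{dist}(y,B)\le C\ell}w(y)+\|\Gamma k\|_B.\tag{23}$$

Subtract the two identities (18). On the event $\chi=\chi'=1$, the segment from $\psi$ to $\psi'$ lies in $\mathcal F$. On this event, both $\psi_y$ and $\psi'_y$ equal $v(x)+O(s/\ell)$ whenever $|y-x|\le\ell$. Equations (13) and (15) therefore give

$$\big(P\nabla U(\psi')-P\nabla U(\psi)\big)(x)=3g_jv(x)^2\,P(\psi'-\psi)(x)+\mathcal E(x),$$

$$|\mathcal E(x)|\le Cs\lambda^{-1/6}\frac{a^2}\lambda\sum_Be^{-c\operatorname{dist}(x,B)/\ell}\|\psi'-\psi\|_B.$$

Take expectations and use (23). By (12), (19) and Cauchy–Schwarz, the complementary event and the remainders $r,r'$ contribute $O(\lambda^{-40}\ell^{-3})$.

Finally, substitute $\langle\psi'-\psi\rangle=Pw+\Gamma k$. Since $D\Gamma k=k-Pk$ and $a^2\ell^2/\lambda\le1$, every term containing $k$ is bounded by $C\|k\|\,q*1_Y$. ∎

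## IV. REPLACING THE BOUNDARY BY A MAGNETIC FIELD

We return to the original units, and write $m_T(x;h)$ for the magnetization on the torus of Sec. III. Distances in this section are in the maximum norm.

**Lemma 4.** *Consider the model on a finite graph, with $\nu\ge\nu_c$. Suppose that the graph contains a copy of $A\subset\mathbb Z^4$ on which the magnetic field vanishes. Then, for $x\in A$ and $b'>0$,*

$$\langle\phi_x\rangle\le(1+\delta(b'))\,m_A^{b'}(x),\qquad\delta(b')=\frac1{b'}\max_z\langle(\phi_z-b')_+\rangle,\tag{24}$$

*where $z$ runs over the outer boundary of $A$.*

*Proof.* Condition on the outer spins $\phi_z$. Raising each of them to $\max(\phi_z,b')$ increases the magnetization, and so does lowering $\nu$ to $\nu_c$. By the concavity in (A3), the result is at most

$$m_A^{b'}(x)+\sum_z(\phi_z-b')_+\,\partial_zm_A^{b'}(x),$$

where $\partial_z$ is the derivative with respect to the boundary value at $z$. Concavity along the ray of constant boundary values gives $b'\sum_z\partial_zm_A^{b'}\le m_A^{b'}$. Now average over the outer spins. ∎

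In the next two lemmas, $A$ lies in $[-CR,CR]^4$ and is also viewed as a subset of $T$.

**Lemma 5.** *For a constant $k\ge0$ and any field $0\le h\le k$,*

$$m_A^0(x;h)\le C_0\big(\lambda^3/R+kR^2\lambda^{-5}\big),\tag{25}$$

$$m_A^0(x;h)\le m_T(x;h)+C\lambda^{-4}\big(\lambda^3/R+kR^2\lambda^{-5}\big).\tag{26}$$

*Proof.* Apply Proposition 2 with $a=\lambda^3/R$ and the constant field $k_0=\lambda^8/R^3$. It gives $m_T(x;k_0)\le Ca$. By concavity, $m_T(x;k)\le Ca(1+k/k_0)$, which has the form of the right side of (25).

At $\nu_c+\varepsilon$, the free magnetization in $A$ is at most $m_T$, by Griffiths' inequality. For $\nu_c\le\nu\le\nu_c+\varepsilon$, inequalities (A3) and (A7) give

$$-\partial_\nu m(x)\le\sum_{y\in A}\langle\phi_x;\phi_y\rangle\,m(y)\le CR^2\max_Am.$$

Since $\varepsilon R^2=\lambda^{-4}$, integration in $\nu$ proves both claims. ∎

**Lemma 6.** *Fix $\rho>0$. Let $X,S\subset A$, and suppose that $S$ contains every site of $\mathbb Z^4$ within distance $\rho R$ of the outer boundary of $X$. Put*

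$$\mu=\lambda^3/R^2,\qquad k=2\mu\Big(\max_Sm_A^b+C_0\lambda^3/R\Big).$$

*Then, for $x\in X$,*

$$m_A^b(x)\le m_A^0(x;k1_S)+R^{-10}.\tag{27}$$

*Proof.* For $0\le t\le1$, add to $H$ the term $t\sum_{y\in S}(\mu\phi_y^2/2-k\phi_y)$, and let $m_t$ be the resulting magnetization. For $y\in S$, Griffiths' inequality, the subadditivity in (A3) and (25) give

$$\mu\,m_t(y)\le\mu\big(m_A^b(y)+m_A^0(y;k)\big)\le k/2+C_0k\lambda^{-2}\le k.$$

The last inequality of (A3) now shows that $m_t$ increases with $t$:

$$\partial_tm_t(x)\ge\sum_{y\in S}\langle\phi_x;\phi_y\rangle\big(k-\mu\,m_t(y)\big)\ge0.$$

At $t=1$, use concavity in $b$, and then drop the added mass from the leading term. This gives

$$m_1(x)\le m_A^0(x;k1_S)+8b\sum_z\langle\phi_x\phi_z\rangle^\mu.$$

Here $z$ runs over the sites of $A$ adjacent to its complement. The two-point function has free boundary conditions, zero field and extra mass $\mu$ on $S$.

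Apply (A5) first to $X$, and then to a box of radius $\rho R/2$ around each outer neighbor of $X$. These boxes lie in $S$, and neither they nor $X$ contain $z$. By (A7), the correlation length at $\nu_c+\mu$ is at most $CR\lambda^{-4/3}$. The sum over $z$ is therefore at most $R^Ce^{-c\lambda^{4/3}}$. ∎

These lemmas give a first bound on the magnetization. Let $m_*(R)=m^1_{[-R,R]^4}(0)$. Apply Lemma 6 with

$$A=[-4R,4R]^4,\qquad X=\{0\},\qquad S=[-2R,2R]^4.$$

Lemma 4 and (A8) give $\max_Sm_A^1\le Cm_*(R)$. Then (25) and (27) give

$$m_*(4R)\le C\lambda^3/R+C\lambda^{-2}m_*(R).$$

For large $R$ the last coefficient is less than $1/8$, so $m_*(4^n)\le Cn^34^{-n}$. Using Lemma 4 once more, we obtain

$$m_A^b(y)\le C\lambda^3/R\qquad\text{if }\operatorname{dist}(y,A^c)\ge\rho R.\tag{28}$$

## V. CONVERGENCE TO THE YAMABE PROFILE

### A. A magnetized wall

Fix bounded smooth domains $\Omega_0\Subset\Omega_1\Subset\Omega_2\Subset\Omega_3$. Fix also two smooth functions $\vartheta$ and $\vartheta'$, with values in $[0,1]$ and constant near infinity:

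- $\vartheta$ vanishes on $\Omega_0$ and equals $1$ outside $\Omega_1$;
- $\vartheta'$ vanishes on a neighborhood of $\overline\Omega_3$.

On the torus, in the units of Sec. III, take

$$\kappa=(\ln\lambda)^4,\qquad a=\frac{\kappa\sqrt\lambda}R,\qquad h(x)=\sqrt{\frac2{g_j}}\,\frac{\kappa^3}{R^3}\,\vartheta(x/R).\tag{29}$$

This field is admissible. Define $\tilde u$ by $v(x)=\sqrt{2/g_j}\,R^{-1}\tilde u(x/R)$. Proposition 2 gives $|\tilde u|\le C\kappa$ and

$$-\Delta_R\tilde u+2\tilde u^3=\kappa^3\vartheta+o(1)\tag{30}$$

uniformly, where $\Delta_R$ is the Laplacian of mesh $1/R$.

Equation (30) obeys a comparison principle up to $o(1)$. To see this, look at an extremum of the difference between $\tilde u$ and a comparison function, and use $(t+t')^3-t^3\ge t'^3/4$ for $t'\ge0$. We apply the principle four times.

1. Comparison with $0$ gives $\tilde u\ge-o(1)$.

2. For $y_0\notin\Omega_2$, the function $\frac\kappa{20}(1-\kappa^2|y-y_0|^2)$ is a subsolution on the ball of radius $1/\kappa$ around $y_0$, where $\vartheta=1$. Hence $\tilde u\ge\kappa/21$ outside $\Omega_2$.

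3. The function $u_{\Omega_3}$ is smooth and bounded near $\overline\Omega_2$. By step 2, $\tilde u\ge u_{\Omega_3}-o(1)$ in $\Omega_2$.

4. At distance $d$ from $\partial\Omega_0$, we have $u_{\Omega_0}\asymp1/d$, and its fourth derivatives are $O(d^{-5})$. On the set $d\ge\kappa^{-2}$, it therefore solves the lattice equation up to $O(\kappa^{10}R^{-2})$. It exceeds $\tilde u$ on the boundary of this set, so $\tilde u\le u_{\Omega_0}+o(1)$ throughout the set.

We next show that the wall screens a much stronger field placed behind it. Take

$$k(x)=k_1\vartheta'(x/R),\qquad0\le k_1\le C\lambda^6/R^3.$$

Let $w$ be the response to the additional field $\lambda^{-14}k$. Proposition 3 applies to it.

Choose a smooth function $f_0$ with $1\le f_0\le C$, constant near infinity, and with $-\Delta f_0\ge c>0$ on $\overline\Omega_2$. Choose a smooth $\theta$, with values in $[0,1]$, equal to $0$ on $\Omega_2$ and to $1$ outside $\Omega_3$. Set $f=f_0e^{-\sqrt\kappa\,\theta}$. Then

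$$-\Delta f+6\tilde u^2f\ge cf\tag{31}$$

everywhere. In $\Omega_2$ this follows from the choice of $f_0$. Outside $\Omega_2$ it follows from $|\Delta f|\le C\kappa f$ and step 2.

Multiply (22) by $f(x/R)$, sum over $x$, and move the operators onto $f$. The derivatives of order $n$ of $f$ are $O(\kappa^{n/2}f)$. Also $\ell/R\le C\lambda^{-1/3}$, $[v]\le C\lambda^{-1/3}a$ and $a^2/\lambda=\kappa^2/R^2$. It follows that $q*f\le Cf$ and

$$P\big(Df+P(3g_jv^2f)\big)=R^{-2}\big(-\Delta f+6\tilde u^2f+o(1)f\big),$$

with the right side evaluated at $x/R$.

By (31), the first term on the right of (22) can be absorbed into the left side. On $Y$ we have $f\le Ce^{-(\ln\lambda)^2}$. Moreover $\ell\ge R/\lambda$ and $|T|\le CR^4\lambda^{16}$. Therefore

$$\sum_xw(x)f(x/R)\le CR^2\,|T|\,\lambda^{-37}R^{-3}\le CR^3\lambda^{-21}.$$

By concavity, the response to the full field $k$ is at most $\lambda^{14}w$. Thus

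$$R^{-4}\sum_{x\in R\Omega_2}\big(m_T(x;h+k)-m_T(x;h)\big)\le C\lambda^{-7}/R.\tag{32}$$

We now pass from $v$ to the magnetization. Let $x_R/R\to x$, and suppose that the closed ball $\mathsf B$ of radius $\rho$ around $x$ lies in $\Omega_0$. An overline will denote the average over the sites $x_R+z$, $|z|\le\rho R$, against a fixed smooth bump function of $z/R$. By (9) and (10),

$$\bar v-\bar m_T=O\big(a\ell/R+\ell^2a^3/\lambda\big)=o(\sqrt\lambda/R).$$

By (8), $\sqrt{2/g_j}\sim3\sqrt\lambda/(2\pi)$. Restoring the original units, steps 3 and 4 and Eq. (32) give

$$\limsup\frac R{\sqrt\lambda}\,\bar m_T(h+k)\le c_*\max_{\mathsf B}u_{\Omega_0},\tag{33}$$

$$\liminf\frac R{\sqrt\lambda}\,\bar m_T(h)\ge c_*\min_{\mathsf B}u_{\Omega_3}.\tag{34}$$

### B. Upper bound

Put $F_R(b)=R\lambda^{-1/2}m_{A_R}^b(x_R)$. Choose the domains so that $x\in\Omega_0$ and $\Omega_3\Subset\Omega'\Subset\Omega$. Let $X=R\Omega'\cap\mathbb Z^4$, and let $S$ be the $\rho R$-neighborhood of its outer boundary.

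For small $\rho$, the set $S$ is at distance at least $\rho R$ from the complement of $A_R$. We can also choose $\vartheta'$ equal to $1$ on $(S+z)/R$ for all $|z|\le\rho R$. By (28), the constant field produced by Lemma 6, which we call $k_1$, is at most $C\lambda^6/R^3$.

Apply Lemma 6, translate by $z$, and use (26) and Griffiths' inequality. This gives

$$m_{A_R}^b(x_R)\le m_T(x_R+z;h+k)+C\lambda^{-1}/R.$$

Average over $z$ and use (33). Then let $\rho\to0$ and $\Omega_0\uparrow\Omega$. By Sec. II B,

$$\limsup F_R(b)\le F_*:=c_*u_\Omega(x)\qquad\text{for every }b>0.\tag{35}$$

### C. Lower bound

Now choose $\Omega\Subset\Omega_0$. For small $\rho$, the field (29) vanishes on $A_R+z$ for all $|z|\le\rho R$. Lemma 4 gives

$$m_T(x_R+z;h)\le(1+\delta(b))\,m_{A_R}^b(x_R).$$

On the torus, each spin has mean $O(a)$. By (A4) and (6), it is sub-Gaussian with bounded variance parameter. Hence $\delta(b)\le Ce^{-cb^2}$ for $b\ge1$, uniformly in $R$.

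Average over $z$ and use (34). Then let $\rho\to0$ and $\Omega_3\downarrow\Omega$. We obtain

$$\liminf F_R(b)\ge\big(1-Ce^{-cb^2}\big)F_*\qquad(b\ge1).\tag{36}$$

The remaining gap between (35) and (36) is closed by analyticity in $b$. By (A6), $F_R$ is analytic with nonnegative real part on the half-plane $\operatorname{Re}b>0$. By (35), $F_R(1)$ is bounded, so the functions $F_R$ form a normal family.

Let $F$ be a subsequential limit, and set $\Phi=(F_*-F)/(F_*+F)$. Then $|\Phi|\le1$ on the half-plane, and $|\Phi(b)|\le Ce^{-cb^2}$ for real $b\ge1$.

For each $t>0$, the function $e^{t(b-1)}\Phi(b)$ is of exponential type. It is bounded on the ray $[1,\infty)$, and bounded by $1$ on the line $\operatorname{Re}b=1$. Apply the Phragmén–Lindelöf principle first in the two quadrants and then in the half-plane $\operatorname{Re}b\ge1$. It shows that the function is bounded by $1$ there. Letting $t\to\infty$ gives $\Phi\equiv0$.

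Thus every subsequential limit equals $F_*$, at every $b>0$. This proves the Theorem. ∎

## VI. RESULTS FOR THE SLAB GEOMETRY

Let $\wp_l$ be the Weierstrass function with invariants $(g_2,g_3)=(1,0)$, whose real half-period is $\omega_l=\Gamma(1/4)^2/(4\sqrt\pi)$. The solution of $u''=2u^3$ that diverges at $0$ and at $1$ is $2\omega_l\,\wp_l(2\omega_ly)^{1/2}$ [2,4].

**Corollary.** *Consider a slab of thickness $R$ with spins $b>0$ on both plates. Let its lateral size be $R'$, with $R'/R\to\infty$, and let the lateral boundary conditions be free, periodic or fixed to $b$. For $0<g<g_*$, the magnetization on the central axis, at height $\lfloor yR\rfloor$ with $0<y<1$, satisfies*

$$m\sim\frac{3\,\omega_l\sqrt{Z\ln R}}{\pi R}\;\wp_l(2\omega_ly)^{1/2}.\tag{37}$$

*Proof.* Let $\Omega^{(n)}=(0,1)\times(-n,n)^3$. Apply Lemma 4 to $R\Omega^{(n)}$, use the Theorem, and let $b'\to\infty$, so that $\delta(b')\to0$ by (A8). This gives $\limsup R\lambda^{-1/2}m\le c_*u_{\Omega^{(n)}}$.

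For the lower bound, $m$ is at least the magnetization in $R\Omega^{(n)}$ with free lateral faces. By subadditivity and Griffiths' inequality, fixing those faces to $b$ increases it by at most the magnetization in the cube $R(-n,n)^4$. The Theorem applied to this cube gives

$$\liminf R\lambda^{-1/2}m\ge c_*u_{\Omega^{(n)}}-C/n.$$

As $n\to\infty$, $u_{\Omega^{(n)}}$ decreases to the maximal solution in the infinite slab. That solution is invariant under lateral translations and diverges at both plates, so it is the one-dimensional solution above. ∎

The Ising data in [4] were fitted with a prefactor $(\ln R)^{1/4}/R$, taken from the finite-size scaling of periodic systems. Equation (37) shows that, for the $\phi^4$ model with fixed boundary spins, the power of the logarithm is $1/2$.

## VII. CONCLUSIONS

We have proved that the Yamabe factor gives the exact scaling limit of the critical magnetization in the weakly coupled four-dimensional $\phi^4$ model. The limit does not depend on the value of the boundary spins. Its normalization is fixed by the universal relation (5).

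The proof requires small $g$, so it does not cover the Ising model. Universality predicts that (5) holds there too, which would give $\hat\rho=1/2$ in the conjecture of [11]. We have not obtained a rate of convergence, and we have not treated opposite or mixed boundary conditions.

A natural next problem is the connected two-point function. Proposition 3 suggests that it converges to a multiple of the Green function of the linearized Yamabe operator $-\Delta+6u_\Omega^2$. We have not proved this.

## APPENDIX A: REMINDERS ABOUT CORRELATION INEQUALITIES

The statements (A1)–(A6) hold for ferromagnetic $\phi^4$ models on finite graphs, with site-dependent masses and fields. Such models are limits of Ising ferromagnets [18]; see [19] for the classical inequalities. Fixed boundary spins act as magnetic fields.

**(A1) Griffiths.** For $h\ge0$, moments of the spins increase with the couplings and the fields, and decrease with the masses.

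**(A2) FKG and Holley.** If $h\le h'$ are real fields, the two measures can be coupled so that $\phi\le\phi'$.

**(A3) Griffiths–Hurst–Sherman.** For $h\ge0$, $\langle\phi_x;\phi_y;\phi_z\rangle\le0$. Thus $m$ is concave along nonnegative directions of the field, and $m(h+h')\le m(h)+m(h')$ for $h,h'\ge0$. Taking $z=y$ gives

$$\tfrac12\langle\phi_x;\phi_y^2\rangle\le\langle\phi_x;\phi_y\rangle\langle\phi_y\rangle.$$

**(A4) Ding–Song–Sun** [14,15]. For every real $h$,

$$0\le\langle\phi_x;\phi_y\rangle_h\le\langle\phi_x\phi_y\rangle_0.$$

This bounds the second derivative of the logarithmic moment generating function of $\sum_x f_x\phi_x$. That variable is therefore sub-Gaussian about its mean, with variance parameter $\sum_{x,y}|f_xf_y|\langle\phi_x\phi_y\rangle_0$.

**(A5) Simon–Lieb** [20]. In zero field, for $x\in X$,

$$\langle\phi_x\phi_z\rangle\le\langle\phi_x\phi_z\rangle_X+\sum_{y\in X,\ y'\notin X,\ y\sim y'}\langle\phi_x\phi_y\rangle_X\,\langle\phi_{y'}\phi_z\rangle.$$

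The subscript $X$ denotes free boundary conditions on $X$. The first term is absent if $z\notin X$.

**(A6) Lee–Yang** [18,21]. For $\operatorname{Re}b>0$, the partition function does not vanish, and $\operatorname{Re}m_A^b(x)\ge0$.

The second claim follows from the first. For an Ising spin with an added field $t$, the partition function has the form $\mathcal Z_+e^t+\mathcal Z_-e^{-t}$. It has no zero with $\operatorname{Re}t\ge0$, so $|\mathcal Z_-|\le|\mathcal Z_+|$. The mean spin $(\mathcal Z_+-\mathcal Z_-)/(\mathcal Z_++\mathcal Z_-)$ thus has nonnegative real part. This property passes to the $\phi^4$ limit.

**(A7) Two-point bounds.** For small $g$ and small $t>0$, the infinite-volume two-point function at $\nu_c+t$ satisfies

$$G_t(x)\le\frac c{1+|x|^2},\qquad G_t(x)\le Ce^{-|x|_\infty/\xi_t},\qquad\xi_t\le Ct^{-1/2}|\ln t|^{1/6},$$

with $c$ absolute. The first two bounds follow from reflection positivity and the infrared bound [19]. The third is due to Hara and Tasaki [6]. By (A1), $G_t$ dominates the two-point function with free boundary conditions. By continuity, the first bound holds for that function at $t=0$ as well.

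**(A8) Second moments.** For $\nu\ge\nu_c$, zero bulk field and boundary spins in $[0,b]$, $\langle\phi_x^2\rangle$ is bounded uniformly in the volume. Indeed, let $Q$ be its maximum. At the maximizing site, the identity $\langle\phi_x\partial_{\phi_x}H\rangle=1$ gives

$$gQ^2+(\nu+8)Q\le1+8\max(Q,b^2).$$

## APPENDIX B: THE EFFECTIVE ACTION

We first state what we use from Secs. 2–4 of [7] and its companion papers [22–24]. These results hold for $L$ sufficiently large and $g$ sufficiently small.

**Change of variables.** For $\nu=\nu_c+\varepsilon$ there are parameters $M^2,g_0,\nu_0,z_0$ with the following property. After the substitution $\phi\to(1+z_0)^{1/2}\phi$, the weight on $T$ is the Gaussian measure of covariance $D^{-1}$ times $\mathcal Z_0=e^{-V_0(T)}$, where

$$V_i(X)=\sum_{x\in X}\Big(\frac{g_i}4\phi_x^4+\frac{\nu_i}2\phi_x^2+\frac{z_i}2\phi_x(-\Delta\phi)_x\Big).$$

As $\varepsilon\to0$, we have $1+z_0\to Z$ and $M^2\asymp\varepsilon|\ln\varepsilon|^{-1/3}$.

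**Covariances** [22]. On $\mathbb Z^4$, $D^{-1}=\sum_{i\ge1}C_i$. Each $C_i$ is positive semidefinite, translation invariant and of range less than $L^i/2$. For derivatives of bounded order,

$$|\nabla^\alpha C_i|\le c\,\big(1+M^2L^{2(i-1)}\big)^{-1}L^{-(i-1)(2+|\alpha|)},\tag{B1}$$

with $c$ absolute. On $T$, the terms $i\ge N$ are replaced by a single covariance. It obeys (B1) with $i=N$ provided $ML^{N-1}\ge1$, which holds here.

**Flow.** Let $j<N$, $\ell=L^j$ and $M\ell\le1$. Then

$$e^{-U}=\text{const}\sum_X\ \prod_{B\not\subset X}I(B)\prod_{Y\in\operatorname{Comp}(X)}K(Y),\qquad I(B)=e^{-V_j(B)}(1+W(B)).\tag{B2}$$

The sum runs over unions of blocks, and distinct components do not touch. The functions $W(B)$ and $K(Y)$ depend only on the field within an absolute number of blocks of $B$ and $Y$. The couplings satisfy

$$|z_j|+\ell^2|\nu_j|\le Cg_j,\qquad\frac1{g_j}\sim9\sum_x\Gamma(x)^2\sim\frac{9\ln\ell}{8\pi^2}\quad(j\to\infty).$$

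Since $\ln\ell\sim\lambda$, this gives (8).

**Norm bounds** [23,24]. Let $p$ be the number of derivatives in the field norm of [23], and let $\mathfrak h\asymp g_j^{-1/4}/\ell$ be its large-field scale. Define

$$|F|_\psi=\sum_{n=0}^2\frac1{n!}\sup_{\|f_i\|\le\mathfrak h}\big|F^{(n)}(\psi)(f_1,\dots,f_n)\big|.$$

This seminorm is submultiplicative, and it is bounded by a constant times the $T_\psi$ seminorm of [23]. The bound on $W$, and the bound $\|K_j\|_{\mathcal W_j}=O(g_j^3)$ along the flow, give for $\|\psi\|\le\mathfrak h$

$$|W(B)|_\psi\le Cg_j^{1/2},\qquad|K(Y)|_\psi\le C^{|Y|}g_j^{3/4+\sigma(|Y|-16)_+}\,\tilde G(Y,\psi).\tag{B3}$$

Here $|Y|$ is the number of blocks, and $\sigma>0$ is absolute. The large-field regulator is

$$\tilde G(Y,\psi)=\prod_{B\subset Y}\exp\Big(\frac{\ell^2}{2\ell_0^2}\inf_f\|\psi-f\|^2\Big),$$

where $f$ ranges over the functions that are affine on a fixed neighborhood of $B$. The constant $\ell_0$ is chosen in [23] so large that, in particular, $C_1(0)\le\ell_0^2L^{-2}$. Hence $\ell_0\to\infty$ as $L\to\infty$.

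**Derivation of (13)–(15).** Choose $f$ so that $\psi-f$ is a smooth cutoff times $\psi$ minus its value at a site of $B$. This gives

$$\tilde G(Y,\psi)\le\exp\big(c|Y|\ell^2[\psi]^2/\ell_0^2\big),$$

with $c$ absolute. Put $\tau=\min(\sigma/2,1/128)$. On $\mathcal F$ we have $\ell^2[\psi]^2\le16c_1^2\ln\lambda$. Since $c_1$ is absolute, we can fix $L$ so large that $\tilde G(Y,\psi)\le\lambda^{\tau|Y|}$ on $\mathcal F$.

On $\mathcal F$ we also have $\|\psi\|\le\mathfrak h$, so $|V_j(B)|_\psi\le C$ and $|I(B)^{-1}|_\psi\le C$. Therefore (B3) yields

$$\Big|K(Y)\prod_{B\subset Y}I(B)^{-1}\Big|_\psi\le\lambda^{-1/2}\big(C\lambda^{-\tau}\big)^{|Y|}.$$

After division by $\prod_BI(B)$, Eq. (B2) is a hard-core polymer gas with these activities. For large $R$, the Kotecký–Preiss condition [25] holds. The cluster expansion of its logarithm then converges absolutely in $|\cdot|_\psi$, because this seminorm is submultiplicative.

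Add to this expansion the single-block terms $\ln(1+W(B))$ and the quadratic parts of $V_j(B)$. Each has seminorm $O(\lambda^{-1/2})$. We obtain (13) with $E=\sum_XE_X$, where $X$ is connected, $E_X$ depends only on the field within distance $C\ell$ of $X$, and

$$\sup_B\sum_{X\supset B}e^{|X|}\,|E_X|_\psi\le C\lambda^{-1/2}.$$

A derivative in a direction $e$ costs a factor $\|e\|/\mathfrak h\le C\lambda^{-1/4}\ell\|e\|$. It vanishes unless $X$ is within distance $C\ell$ of the support of $e$. This proves (14).

For the second derivative, multiply $f$ by a smooth cutoff equal to $1$ on the set on which $E_X$ depends. The norm of the product is at most $C\sum_B\|f\|_B$, summed over the blocks within distance $C\ell$ of $X$. Each such block satisfies $\operatorname{dist}(x,B)\le C|X|\ell$. The factor $e^{|X|}$ then supplies the exponential decay in (15).
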